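\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=29mm]{geometry}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathcal P}
\newcommand{\KK}{\mathcal K}
\newcommand{\DD}{\mathcal D}
\newcommand{\GG}{\mathcal G}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\jp}[1]{\langle #1\rangle}
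\newcommand{\qc}{q_{\mathrm c}}
\newcommand{\eps}{\varepsilon}

\title{\textbf{The Critical Stein--Tomas Exponent for H\"ormander Operators
and Eigenfunctions in Three Dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the critical exponent in the variable coefficient Stein--Tomas
theorem in three dimensions, without any curvature hypothesis. Let $T^\lambda$
be an oscillatory integral operator whose smooth phase $\Phi$ on
$\R^3\times\R^2$ has mixed Hessian of rank two. We prove that
$\norm{T^\lambda}_{L^2\to L^q}\lesssim\lambda^{-3/q}$ holds near a point for
$q>\qc$ and fails for $q<\qc$, where
$$\qc=2\sup h(\ell_1\ell_2\ell_3).$$
Here $h$ is Varchenko's height, and $\ell_1,\ell_2,\ell_3$ run over affine
coordinate systems centered at the corresponding point of the surface
$\nabla_x\Phi(x,\cdot)$. More generally, for every $q\ge4$ the norm of
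$T^\lambda$ is determined by Knapp examples up to a factor $\lambda^\eps$.
As a consequence, we find the critical exponent for the spectral cluster
estimates of every positive elliptic operator on a closed three-manifold.
For phases linear in $x$ we obtain the non-endpoint $L^2$ restriction theorem
for all smooth surfaces in $\R^3$, with an exponent that depends only on the
Taylor series. The proof combines polynomial partitioning in the frequency
variable with a decomposition of the family of phases into almost flat
semialgebraic pieces.
\end{abstract}

\section{Introduction}

\subsection{Background}

Let $\mathcal U\subset\R^3\times\R^2$ be bounded and open. Let $\Phi$ be a real
smooth function on a neighborhood of $\overline{\mathcal U}$ on which
\begin{equation}\label{eq:rank}
 \operatorname{rank}\partial_x\partial_\xi\Phi(x,\xi)=2.
\end{equation}
For $a\in C_c^\infty(\mathcal U)$ and $\lambda\ge1$, the associated H\"ormander
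operator \cite{Hormander} is
\[
 T^\lambda f(x)=\int_{\R^2}e^{i\lambda\Phi(x,\xi)}a(x,\xi)f(\xi)\dd\xi .
\]
By \eqref{eq:rank}, each map $\gamma_x=\nabla_x\Phi(x,\cdot)$ parametrizes an
immersed surface in $\R^3$, which we call a \emph{frozen surface}. We study the
inequality
\begin{equation}\label{eq:ST}
 \norm{T^\lambda f}_{L^q(\R^3)}\le C\lambda^{-3/q}\norm f_{L^2(\R^2)},
 \qquad\lambda\ge1 .
\end{equation}
When $\Phi(x,\xi)=x\cdot\gamma(\xi)$, this is the $L^2$ Fourier extension
estimate for the surface $\gamma$. General phases arise from parametrices, and
\eqref{eq:ST} then controls the $L^q$ norms of eigenfunctions.

If the frozen surfaces have nonvanishing Gaussian curvature, Stein's theorem
\cite[Chapter~IX]{Stein} gives \eqref{eq:ST} for $q\ge4$. One nonvanishing
principal curvature gives $q\ge6$; see Mockenhaupt, Seeger, and Sogge
\cite{MSS} and Bak and Seeger \cite{BS}. The eigenfunction estimates for
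curved cospheres are due to Sogge \cite{Sogge} and Seeger and Sogge \cite{SS};
see also Koch, Tataru, and Zworski \cite{KTZ}.

For degenerate surfaces, the sharp results known to us concern phases that are
linear in $x$. Ikromov and M\"uller \cite{IM} found the exact range of $q$,
including the endpoint, for all analytic surfaces of finite type and for a
large class of smooth ones. In nonadapted coordinates their theorem requires
a factorization of the graphing function, called Condition~(R). Palle
\cite{Palle} obtained mixed norm versions, and Li \cite{Li} treated all smooth
surfaces with the affine surface measure. A flat perturbation can destroy
Condition~(R). In response to a question of M\"uller \cite{Muller}, Li, Wang,
and Wang \cite{LWW} showed that the open range of exponents for the graph of
$(\xi_2-\xi_1^m)^n$ is nevertheless unchanged by flat perturbations.

That stability result is our starting point. We allow an arbitrary smooth
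surface, and we allow the perturbation to depend on $x$. The degenerate set of
the frozen surface then moves with $x$, so that the decompositions along a
fixed root used in \cite{IM,LWW} are no longer available. We show that the
critical exponent can still be read off from a single frozen surface.

\subsection{Main results}

Let $F$ be a smooth function near $\xi_0\in\R^2$ with $F(\xi_0)=0$. Its
\emph{height} \cite{Varchenko} is
\begin{equation}\label{eq:height}
 h(F)=\sup\frac1{\kappa_1+\kappa_2}.
\end{equation}
The supremum is over all smooth local coordinates $y$ centered at $\xi_0$ and
all $\kappa_1,\kappa_2>0$ such that the Taylor series of $F$ contains only
monomials $y^\alpha$ with $\kappa\cdot\alpha\ge1$. Equivalently, $h(F)$ is the
supremum of the Newton distances of $F$. For a smooth immersion $\gamma$ into
$\R^3$, define
\begin{equation}\label{eq:qc}
 \qc(\gamma,\xi_0)=2\sup_{\nu_1,\nu_2,\nu_3}
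 h\Bigl(\,\prod_{j=1}^3\nu_j\cdot\bigl(\gamma-\gamma(\xi_0)\bigr)\Bigr),
\end{equation}
where $\nu_1,\nu_2,\nu_3$ run over the bases of $\R^3$. Taking $\nu_3$ normal to
the surface shows that $\qc\ge4$. The exponent is finite exactly when the
surface is of finite type at $\xi_0$, and it depends only on the Taylor series
of $\gamma$ there.

\begin{theorem}\label{thm:main}
Suppose that $\Phi$ satisfies \eqref{eq:rank}, and let $2\le q<\infty$.
\begin{enumerate}
\item[\textup{(i)}] If $q>\qc(\gamma_x,\xi)$ for every $(x,\xi)\in\supp a$, then
\eqref{eq:ST} holds.
\item[\textup{(ii)}] If \eqref{eq:ST} holds, then $q\ge\qc(\gamma_x,\xi)$
whenever $a(x,\xi)\ne0$.
\item[\textup{(iii)}] The function $(x,\xi)\mapsto\qc(\gamma_x,\xi)$ is upper
semicontinuous on $\mathcal U$.
\end{enumerate}
\end{theorem}

Below the critical exponent the decay of $T^\lambda$ is slower, and it depends
on how the frozen surfaces vary with $x$. Our second theorem identifies the
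decay for all $q\ge4$. Call a measurable product set $X\times\Omega$ a
\emph{Knapp set} if
\[
 \lambda\,\abs{\Phi(x,\xi)-\Phi(x',\xi)-\Phi(x,\xi')+\Phi(x',\xi')}\le1
 \qquad(x,x'\in X,\ \xi,\xi'\in\Omega).
\]
For $\mathcal W\subset\mathcal U$, put
\[
 \KK_q(\lambda,\mathcal W)=\sup\bigl\{\abs X^{1/q}\abs\Omega^{1/2}:
 X\times\Omega\subset\mathcal W\text{ is a Knapp set}\bigr\}.
\]

\begin{theorem}\label{thm:knapp}
Suppose that $\Phi$ satisfies \eqref{eq:rank}. For $4\le q<\infty$, $\eps>0$,
and $\lambda\ge1$,
\begin{equation}\label{eq:knappupper}
 \norm{T^\lambda}_{L^2\to L^q}\le C_\eps\lambda^\eps\,\KK_q(\lambda,\mathcal U).
\end{equation}
Conversely, if $a$ is real and $a\ge1$ on $\mathcal W$, then
$\norm{T^\lambda}_{L^2\to L^q}\ge\frac12\KK_q(\lambda,\mathcal W)$.
\end{theorem}

Theorem~\ref{thm:knapp} has no finite type hypothesis. We do not treat the
endpoint in Theorem~\ref{thm:main} or the range $q<4$ in
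Theorem~\ref{thm:knapp}. The restriction to three dimensions is essential for
the stability statements: semicontinuity fails in $\R^4$, and invariance under
flat perturbations fails in $\R^5$ (Remark~\ref{rem:higher}).

\subsection{Consequences for eigenfunctions and for smooth surfaces}

Let $\mathsf P$ be a self-adjoint classical pseudodifferential operator of
order one on a closed three-dimensional manifold, with principal symbol $p>0$.
Let $\chi_\lambda$ be its spectral projector onto $[\lambda,\lambda+1]$. Denote
by $\qc(\mathsf P)$ the supremum of \eqref{eq:qc} over all points of all the
cospheres $\{\xi:p(x,\xi)=1\}$.

\begin{corollary}\label{cor:eigen}
The estimate
\begin{equation}\label{eq:cluster}
 \norm{\chi_\lambda}_{L^2\to L^q}\le C\lambda^{3(\frac12-\frac1q)-\frac12},
 \qquad\lambda\ge1,
\end{equation}
holds for $\qc(\mathsf P)<q<\infty$ and fails for $2\le q<\qc(\mathsf P)$.
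\end{corollary}

For $\mathsf P=\sqrt{-\Delta_g}$ one has $\qc(\mathsf P)=4$, which is Sogge's
exponent. If $\mathsf P$ is the $m$th root of a positive elliptic differential
operator of order $m$, the cospheres are compact analytic surfaces, and
$\qc(\mathsf P)$ is finite.

\begin{corollary}\label{cor:restriction}
Let $\phi$ be real and smooth near $0\in\R^2$, let $\gamma(\xi)=(\xi,\phi(\xi))$,
and let $2\le q<\infty$. If $q>\qc(\gamma,0)$, then on some neighborhood $U$ of
the origin,
\[
 \Bigl\|\int_Ue^{ix\cdot\gamma(\xi)}f(\xi)\dd\xi\Bigr\|_{L^q(\R^3)}
 \le C\norm f_{L^2(U)}.
\]
If $q<\qc(\gamma,0)$, there is no such neighborhood. In particular, the critical
exponent of every smooth surface in $\R^3$ is invariant under flat
perturbations.
\end{corollary}

By comparing the two results, $\qc$ equals the exponent $2h^r(\phi)+2$ of
Ikromov and M\"uller wherever their theorem applies. Thus \eqref{eq:qc} is also
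a formula for their restriction height $h^r$. For example,
\[
 2h\bigl(\xi_1\xi_2(\xi_2-\xi_1^m)^n\bigr)
 =\max\Bigl\{2+\frac{2mn}{m+1},\,2n\Bigr\}\qquad(m,n\ge2)
\]
is the exponent in \cite{LWW}. For that family, \cite{LWW} obtains a
neighborhood independent of $q$, whereas ours may depend on $q$.

\subsection{Structure of the proof}

The core of the paper is a uniform estimate for polynomial phases, stated in
Section~\ref{sec:poly}. We estimate the operator simultaneously on all curved
frequency cells of a fixed degree. This class of cells is closed under
rescaling, and it allows a thin neighborhood of any algebraic curve to be
removed by the triangle inequality.

We then use a broad--narrow dichotomy in the manner of Bourgain and Guth
\cite{BG}, in which narrow means close to an algebraic curve, as in \cite{BD}.
Section~\ref{sec:broad} treats the broad part. We regard the phases
$\Phi(x,\cdot)$ as a three-dimensional semialgebraic subset of a space of
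polynomials. A theorem of Kurdyka splits this set into boundedly many almost
flat pieces, and on these pieces $L^2$ arguments suffice.
Section~\ref{sec:narrow} treats the narrow part, where the curve depends on $x$.
We apply polynomial partitioning \cite{GK,Guth} to the density $\abs f^2$. A
curve enters $O(D)$ of the $D^2$ parts, and this square root saving pays for the
lack of cancellation along the curve.

Section~\ref{sec:main} deduces the two theorems. The stability of the Knapp
condition comes from Karpushkin's theorem, applied to the products in
\eqref{eq:qc}. These products are analogous to the basis type divisors of
Fujita and Odaka \cite{FO}. The corollaries are proved in
Section~\ref{sec:consequences}.

\subsection{Notation}

We write $A\lesssim B$ for $A\le CB$, and subscripts record further parameters
on which $C$ may depend. We put $\jp k=1+\abs k$, and $e_k(z)=e^{ik\cdot z}$ for
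$k\in\Z^2$. The closed ball of radius $r$ about $0\in\R^3$ is $B_r$, and
\[
 Q=[-1,1]^2,\qquad Q^*=[-1,1]\times[-3,3].
\]
The complexity of a semialgebraic set bounds the number and the degrees of the
polynomials that define it. We use without comment the standard facts on cell
decomposition and dimension, with bounds depending only on the complexity;
see \cite{BCR}.

Functions may take values in a Hilbert space, in which case $\abs\cdot$ is the
norm and products are tensor products. By Minkowski's inequality, an
$L^2\to L^q$ bound with $q\ge2$ extends to such functions with the same constant.

\subsection{AI usage}

This paper was produced by an AI system and has not been refereed.

\section{A uniform estimate for polynomial phases}\label{sec:poly}

In Sections~\ref{sec:poly}--\ref{sec:narrow} we fix $4\le q<\infty$,
$0<\eps<1/4$, and integers $N\ge2$ and $L>1/\eps$. Implicit constants may depend
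on these four numbers.

\subsection{Curved cells}

A \emph{cell} is a map
\[
 \psi(u,v)=(\alpha+\ell u,\ p(u)+wv),\qquad \ell,w>0,
\]
where $p$ is a real polynomial of degree at most $L$ and $\psi(Q^*)\subset Q^*$.
We write $\abs\psi=\ell w\le1$ for its Jacobian, and we say that $\psi$ covers
the set $\psi(Q)$. The identity is a cell, and a composition of two cells is a
cell.

Let $\PP$ be the space of real polynomials in $z=(u,v)$ of degree at most $NL$
that vanish at the origin, with the Euclidean norm $\norm\cdot$ of the
coefficients. Let $R\ge3$. Let $\Psi(x,\xi)$ be a real polynomial of degree at
most $N$ such that, on $B_3\times Q^*$,
\begin{equation}\label{eq:normal}
 \abs{\nabla_\xi\partial_{x_1}\Psi-(1,0)}
 +\abs{\nabla_\xi\partial_{x_2}\Psi-(0,1)}
 +\abs{\nabla_\xi\partial_{x_3}\Psi}\le\eps_0,
\end{equation}
where $0<\eps_0\le1$. For a cell $\psi$, define
\[
 \Theta^\psi_x=R\bigl[\Psi(x,\psi(\cdot))-\Psi(x,\psi(0))\bigr]\in\PP,
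 \qquad E_\psi f(x)=\int_Qe^{i\Theta^\psi_x(z)}f(z)\dd z .
\]
Set
\begin{equation}\label{eq:Kstar}
 \KK^*=\sup_\psi\,\sup_{P\in\PP}\ \abs\psi^{1/2}\,
 \bigl|\{x\in B_3:\norm{\Theta^\psi_x-P}\le1\}\bigr|^{1/q}.
\end{equation}

\begin{proposition}\label{prop:poly}
If $\eps_0$ is sufficiently small in terms of $q,\eps,N,L$, then
\[
 \Bigl\|\int_Qe^{iR\Psi(x,\xi)}f(\xi)\dd\xi\Bigr\|_{L^q(B_1)}
 \lesssim R^{4\eps}\KK^*\norm f_{L^2(Q)}.
\]
\end{proposition}

\subsection{Reduction to a single step}

We work with the weight
\[
 \omega(x)=R^{-3\max(\abs x-1,0)}\mathbf 1_{B_3}(x),
\]
and $\norm\cdot_\omega$ denotes the norm of $L^q(\omega\dd x)$. Put
\[
 \mathcal C=\sup_\psi\ \abs\psi^{1/2-\eps}\norm{E_\psi}_{L^2(Q)\to L^q(\omega)}.
\]
This number is finite, since $\abs{E_\psi f}\le2\norm f_2$. Fix a cell $\psi$,
omit it from the notation for $\Theta$ and $E$, and set
\[
 A=\mathcal C\abs\psi^{\eps-1/2},\qquad M=\KK^*\abs\psi^{-1/2}.
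\]
We shall prove that
\begin{equation}\label{eq:step}
 \norm{Ef}_\omega\le\bigl(\tfrac12A+C(\log R)^2M\bigr)\norm f_2 .
\end{equation}

Three properties of $E$ will be used. First, the change of variables
$z=\psi'(z')$ and the definition of $\mathcal C$, applied to $\psi\circ\psi'$,
give
\begin{equation}\label{eq:subcell}
 \norm{Ef}_\omega\le A\abs{\psi'}^\eps\norm f_2
 \quad\text{if $\psi'$ is a cell and $f$ vanishes outside $\psi'(Q)$.}
\end{equation}
In particular, $\norm{Ef}_\omega\le A\norm f_2$ for all $f$. Second,
\begin{equation}\label{eq:ball}
 \bigl|\{x\in B_3:\norm{\Theta_x-P}\le1\}\bigr|\le M^q\qquad(P\in\PP).
\end{equation}
Third, choose $j_0\in\{1,2\}$ so that the component $\psi_{j_0}-\psi_{j_0}(0)$
has the larger norm, and write
\[
 R\bigl(\psi_{j_0}-\psi_{j_0}(0)\bigr)=\Lambda\zeta,
 \qquad \Lambda>0,\quad \zeta\in\PP,\quad\norm\zeta=1.
\]
Then $R\abs{D\psi}\lesssim\Lambda\lesssim R$ on $Q$. All norms on $\PP$ are
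equivalent, so \eqref{eq:normal} and the chain rule give
\begin{equation}\label{eq:zeta}
 \norm{\nabla_x\Theta_x}\lesssim\Lambda,\qquad
 \norm{\partial_{x_{j_0}}\Theta_x-\Lambda\zeta}\lesssim\eps_0\Lambda
 \qquad(x\in B_3).
\end{equation}
The first of these bounds and \eqref{eq:ball} imply
\begin{equation}\label{eq:Mlower}
 M^q\gtrsim(1+\Lambda)^{-3}\gtrsim R^{-3}.
\end{equation}
Hence \eqref{eq:step} is trivial if $\Lambda\le(\log R)^2$ or if $R$ is bounded.
In its proof we may assume that $R$ is large and that $\Lambda\ge(\log R)^2$.

\begin{proof}[Proof of Proposition~\ref{prop:poly}, assuming \eqref{eq:step}]
Applied to the identity cell, \eqref{eq:Mlower} gives $\KK^*\gtrsim R^{-3/4}$.
If $\abs\psi\le R^{-3}$, it follows that
$\abs\psi^{1/2-\eps}\norm{E_\psi}\lesssim\KK^*$. For all other cells we multiply
\eqref{eq:step} by $\abs\psi^{1/2-\eps}$. Taking the supremum over $\psi$ gives
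\[
 \mathcal C\le\tfrac12\mathcal C+CR^{3\eps}(\log R)^2\KK^*.
\]
Thus $\mathcal C\lesssim R^{4\eps}\KK^*$. The proposition is the case of the
identity cell.
\end{proof}

\subsection{Thin sets}

\begin{lemma}\label{lem:thin}
For every $D\ge1$ and $\delta>0$ there is $\sigma=\sigma(D,\delta,\eps,L)>0$ with
the following property. Let $P\ne0$ be a real polynomial of degree at most $D$,
and suppose that $f$ vanishes outside
$\{z\in Q:\abs{P(z)}\le\sigma\sup_Q\abs P\}$. Then
\[
 \norm{Ef}_\omega\le\delta A\norm f_2 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:subcell} and the triangle inequality, it suffices to cover the
sublevel set by finitely many cells $\psi_i$ with
$\sum_i\abs{\psi_i}^\eps\le\delta$.

Fix $P_0$ with $\sup_Q\abs{P_0}=1$. Outside finitely many vertical lines, its
zero set in $Q$ is a finite union of analytic graphs $v=g(u)$. Cover
neighborhoods of these lines by vertical strips, so thin that they contribute at
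most $\delta/2$ to the sum. Over the remaining compact intervals, the functions
$g$ have bounded derivatives of order $L+1$. Divide these intervals into
$O(r^{-1})$ pieces of length at most $r$, and on each piece replace $g$ by its
Taylor polynomial of degree $L$. This covers a neighborhood of the graphs by
$O(r^{-1})$ cells with $\ell\le r$ and $w=O_{P_0,\delta}(r^{L+1})$. Their
contribution is $O_{P_0,\delta}(r^{(L+2)\eps-1})$, which is at most $\delta/2$
for small $r$.

On the uncovered part of $Q$ we have $\abs{P_0}\ge3\sigma_0$ for some
$\sigma_0>0$. The same cells therefore cover $\{\abs P\le\sigma_0\}$ whenever
$\sup_Q\abs{P-P_0}\le\sigma_0$. The lemma follows because the set of normalized
polynomials is compact.
\end{proof}

Since $\zeta(0)=0$, we have $\sup_Q\abs{\zeta-t}\gtrsim1$ for every $t\in\R$.
The lemma therefore applies to all sufficiently thin strips
$\{z\in Q:\zeta(z)\in I\}$, uniformly in the position of the interval $I$.

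We shall also use the following separation of variables. Let $f$ be supported
in a square or a disc, and let $b$ be smooth on its concentric double. After
multiplying $b$ by a cutoff and expanding in a Fourier series, we have
\begin{equation}\label{eq:separate}
 \Bigl|\int bf\Bigr|\lesssim\norm b_{C^3}
 \sum_{k\in\Z^2}\jp k^{-3}\Bigl|\int e_kf\Bigr|.
\end{equation}
We use this for $Q$ and for small discs. In the second case the constant also
depends on the radius.

\section{The broad estimate}\label{sec:broad}

Let $K$ be a positive integer, and tile $Q$ by closed squares $\tau$ of side
$1/K$. Put $D_0=8NL$. A family $\GG$ of these squares is \emph{generic} if no
nonzero real polynomial of degree at most $D_0$ has a zero in every
$\tau\in\GG$.

\begin{proposition}\label{prop:broad}
Let $\delta>0$, and let $\eps_0$ be sufficiently small in terms of $K$ and
$\delta$. Suppose that $\GG$ is generic. For each $\tau\in\GG$, let $f_\tau$ be a
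Hilbert space valued function supported in $\tau$, with $\norm{f_\tau}_2\le1$.
Then $F=\min_{\tau\in\GG}\abs{Ef_\tau}$ satisfies
\[
 \norm F_\omega\le\delta A+C_{K,\delta}(\log R)M .
\]
\end{proposition}

We keep this notation throughout the section. Note that $F\le2$.

\subsection{Flat pieces of a semialgebraic set}

A set $Y\subset\PP$ is \emph{$\eta$-flat along} a linear subspace $V\subset\PP$ if
\[
 \dist(P-P',V)\le\eta\norm{P-P'}\qquad(P,P'\in Y).
\]
We use a theorem of Kurdyka \cite{Kurdyka}, in the version for families given in
\cite{KP}. It states that a semialgebraic subset of $\R^n$ is a finite disjoint
union of semialgebraic sets in each of which any two points $P,P'$ can be joined
by an arc of length at most $C_n\abs{P-P'}$. The number and the complexity of
the pieces are bounded in terms of $n$ and the complexity of the given set, and
$C_n$ depends only on $n$.

\begin{lemma}\label{lem:flat}
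Let $Y\subset\PP$ be semialgebraic of dimension at most $j\le3$, and let
$\eta>0$. Then $Y$ has a finite semialgebraic partition into sets each of which
is $\eta$-flat along a subspace of dimension $j$. The number and the complexity
of the pieces are bounded in terms of $\eta$ and the complexity of $Y$.
\end{lemma}

\begin{proof}
Let $n=\dim\PP$. Stratify $Y$ into $C^1$ manifolds, and fix a fine finite net of
$j$-dimensional subspaces. Partition each stratum so that, on each part, all unit
tangent vectors of the stratum lie within $\eta/C_n$ of a single member $V$ of
the net. Apply Kurdyka's theorem to each part. Integrating the tangent vector
along an arc from $P'$ to $P$ gives $\dist(P-P',V)\le\eta\norm{P-P'}$.
\end{proof}

\subsection{Transversality and a direct estimate}

Let $V\subset\PP$ have dimension at most three. For $z_1,\dots,z_k\in Q$, let
$\DD^V_k(z_1,\dots,z_k)$ be the determinant, in an orthonormal basis of $V$, of
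the quadratic form
\[
 g\longmapsto\sum_{i=1}^k\abs{\nabla g(z_i)}^2 .
\]
This is a nonnegative polynomial of degree at most $6NL$ in each $z_i$. For
$k\le3$ the eigenvalues of the form are bounded, so
\begin{equation}\label{eq:transverse}
 \sum_{i=1}^k\abs{\nabla g(z_i)}^2\gtrsim\DD_k^V(z_1,\dots,z_k)\norm g^2
 \qquad(g\in V).
\end{equation}
Every nonzero $g\in\PP$ has a nonzero gradient somewhere in $Q$. Choosing the
points one at a time, we see that $\DD^V_k\not\equiv0$ when $k=\dim V$. By
compactness of the Grassmannian,
\begin{equation}\label{eq:full}
 \sup_{Q^k}\DD^V_k\gtrsim1\qquad\text{if }k=\dim V .
\end{equation}

Genericity is used in the following way. By compactness, for any points
$z_\tau\in\tau$ and any polynomial $P$ of degree at most $D_0$, we have
$\max_{\tau\in\GG}\abs{P(z_\tau)}\gtrsim_K\sup_Q\abs P$. Apply this in each
variable in turn. If $k\le3$ and $P(z_1,\dots,z_k)$ has degree at most $D_0$ in
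each $z_i$, we find $\tau_1,\dots,\tau_k\in\GG$, not necessarily distinct, with
\begin{equation}\label{eq:generic}
 \abs{P(z_{\tau_1},\dots,z_{\tau_k})}\gtrsim_K\sup_{Q^k}\abs P .
\end{equation}

We may also \emph{localize at scale $r$}. Divide each $\tau$ into squares of
diameter at most $r$, and split $f_\tau$ accordingly. Then $F$ is at most
$C_{K,r}$ times the maximum of $C_{K,r}$ functions of the same form, in each of
which $f_\tau$ is supported within distance $r$ of a point $z_\tau\in\tau$.

\begin{lemma}\label{lem:direct}
For every $\theta>0$ there is $\eta_0=\eta_0(K,\theta)>0$ with the following
property. Let $k\in\{2,3\}$ satisfy $2k\le q$. Suppose that
$\sup_{Q^k}\DD_k^V\ge\theta$, that $Y$ is $\eta_0$-flat along $V$, and that
$X\subset B_3$ is a measurable set with $\dist(\Theta_x,Y)\le\rho$ for all
$x\in X$. Then
\[
 \int_XF^q\dd x\lesssim_{K,\theta,\rho}M^q .
\]
\end{lemma}

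\begin{proof}
Localize at a small scale $r=r(K,\theta)$. By \eqref{eq:generic} and
\eqref{eq:transverse}, we can choose $\tau_1,\dots,\tau_k$ so that the points
$z_i=z_{\tau_i}$ satisfy
\[
 \max_i\abs{\nabla g(z_i)}\gtrsim_{K,\theta}\norm g\qquad(g\in V).
\]
The constant here does not depend on $r$. Let $\chi_i$ be a smooth real cutoff
that equals one on the disc of radius $r$ about $z_i$ and is supported in the
disc of radius $2r$. Define
\[
 SG(x)=\int_{(\R^2)^k}\prod_{i=1}^k
 \bigl(e^{i\Theta_x(w_i)}\chi_i(w_i)\bigr)\,G(w_1,\dots,w_k)\dd w,
 \qquad x\in X.
\]
The kernel of $SS^*$ is
\[
 \prod_{i=1}^k\int e^{iP(w)}\chi_i(w)^2\dd w,\qquad P=\Theta_x-\Theta_{x'}.
\]
We have $\dist(P,V)\le\eta_0\norm P+4\rho$. Suppose that
$\norm P\ge4\rho/\eta_0$. If $\eta_0$ and $r$ are small enough, then
$\abs{\nabla P}\gtrsim_{K,\theta}\norm P$ on the support of some $\chi_i$. All
derivatives of $P$ are $O(\norm P)$ there. Integration by parts therefore bounds
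the kernel, for all $x,x'\in X$, by
\[
 C_{K,\theta,\rho}\bigl(1+\norm{\Theta_x-\Theta_{x'}}\bigr)^{-\dim\PP-1}.
\]
By \eqref{eq:ball} and Schur's test, $\norm{SS^*}\lesssim_{K,\theta,\rho}M^q$.
Taking $G=f_{\tau_1}\otimes\dots\otimes f_{\tau_k}$ gives
\[
 \int_XF^{2k}\le\int_X\prod_{i=1}^k\abs{Ef_{\tau_i}}^2
 \lesssim_{K,\theta,\rho}M^q.
\]
The lemma follows, since $F\le2$ and $q\ge2k$.
\end{proof}

\subsection{Pieces on which the surface is close to a curve}

When $q<6$, Lemma~\ref{lem:direct} does not cover the three-dimensional spaces
$V$ for which $\DD_2^V$ is small. We show next that the elements of such a space
are locally almost functions of $\zeta$, and that this yields a square function
estimate.

Let $J(x)$ be the three-dimensional Jacobian of the map $x\mapsto\Theta_x$.
Suppose that $X\subset B_3$ is semialgebraic, that $x\mapsto\Theta_x$ is
injective on $X$, and that its image $\Theta(X)$ is $\frac12$-flat along a
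three-dimensional space $V$. Let $\mathbf g=(g_1,g_2,g_3)$ be an orthonormal
basis of $V$. Write the orthogonal projection of $\Theta_x$ onto $V$ as
$y(x)\cdot\mathbf g$. The map $y:X\to\R^3$ is injective, and in the interior of
$X$ its Jacobian is comparable to $J$. Define
\[
 X^\rho=\{x\in X:y(x)+B_\rho\subset y(X)\}.
\]
Partition $\R$ into intervals $I$ of length $1/\rho$, and put
\[
 \mathcal S_\rho f=\sum_{k\in\Z^2}\sum_{l\in\Z}\jp k^{-3}\jp l^{-2}
 \Bigl(\sum_I\bigl|E\bigl(e^{il\rho\zeta}e_kf\,
 \mathbf 1_{\{\zeta\in I\}}\bigr)\bigr|^2\Bigr)^{1/2}.
\]
Minkowski's inequality and Lemma~\ref{lem:thin} give
\begin{equation}\label{eq:Srho}
 \norm{\mathcal S_\rho f}_\omega\le\delta(\rho)A\norm f_2,
 \qquad\delta(\rho)\to0\quad\text{as }\rho\to\infty,
\end{equation}
where the function $\delta(\rho)$ depends only on the fixed parameters.

\begin{lemma}\label{lem:curve}
There is $r=r(K)>0$ such that, for every $\rho\ge\rho_0(K)$, the following holds
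with some $\theta=\theta(K,\rho)\in(0,\frac12)$. Let $X$ and $V$ be as above.
Assume that $\Theta(X)$ is $\theta$-flat along $V$, that
$\sup_{Q^2}\DD_2^V\le\theta$, and that $\eps_0\le\theta$. Assume also that $J$ and
$\omega$ are positive on $X$ and that each varies there by a factor of at most
two. Then
\[
 \int_{X^\rho}F^q\,\omega\dd x\le C_K\sum_{f'}\int_X(\mathcal S_\rho f')^q\,
 \omega\dd x .
\]
The sum is over the pieces $f'$ obtained by localizing the $f_\tau$ at scale $r$.
The constant $C_K$ does not depend on $\rho$.
\end{lemma}

\begin{proof}
We may assume that $X$ has an interior point, since otherwise it has measure
zero.

\smallskip\noindent\emph{1. Approximation by curves.}
At an interior point, $\partial_{x_{j_0}}\Theta_x$ is a limit of rescaled secants
of $\Theta(X)$. By \eqref{eq:zeta}, it follows that
$\dist(\zeta,V)\lesssim\theta$. We claim that, for small $\theta$,
\begin{equation}\label{eq:wedge}
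 \norm{\det(\nabla g_i,\nabla\zeta)}_{C^3(2Q)}\le1/\rho,\qquad i=1,2,3.
\end{equation}
If not, compactness produces $V$ and $\zeta\in V$ such that $\DD_2^V\equiv0$,
while $\nabla g(z_1)$ and $\nabla\zeta(z_1)$ are independent for some $g\in V$
and $z_1\in Q$. The elements of $V$ whose gradient vanishes at $z_1$ then form a
line. Choose $z_2\in Q$ at which a generator of this line has nonzero gradient.
Then $\DD_2^V(z_1,z_2)>0$, which is a contradiction. We also require
$\theta\le1/\rho$.

Localize at scale $r$. Apply \eqref{eq:generic} to the polynomial
$\DD_3^V(z_1,z_2,z_3)\prod_j\abs{\nabla\zeta(z_j)}^2$. Its supremum is
$\gtrsim1$, by \eqref{eq:full} and because the norm of a product of polynomials
of bounded degree is comparable to the product of their norms. We obtain three
pieces $f_1,f_2,f_3$, supported within $r$ of points $z_1,z_2,z_3$, such that
\begin{equation}\label{eq:threepoints}
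 \abs{\nabla\zeta(z_j)}\gtrsim_K1,\qquad
 \max_j\abs{\nabla(y\cdot\mathbf g)(z_j)}\gtrsim_K\abs y\quad(y\in\R^3).
\end{equation}
Near $z_j$ we use the coordinates $(\zeta,t)$. Here $t$ is an affine function
that vanishes at $z_j$ and whose gradient is a unit vector orthogonal to
$\nabla\zeta(z_j)$. Let $\Gamma_j(\zeta)\in\R^3$ be the value of $\mathbf g$ on
$\{t=0\}$. In these coordinates
\[
 \partial_tg_i=\frac{\det(\nabla\zeta,\nabla g_i)}{\det(\nabla\zeta,\nabla t)}.
\]
If $r$ is small in terms of $K$, then \eqref{eq:wedge} gives
\begin{equation}\label{eq:curveapprox}
 \norm{\mathbf g-\Gamma_j\circ\zeta}_{C^3}\lesssim_K1/\rho
 \quad\text{on the disc of radius $2r$ about $z_j$.}
\end{equation}
The curves $\Gamma_j$ are defined on intervals about $\zeta(z_j)$ of length
$\gtrsim_K1$, and their derivatives are $O_K(1)$. For large $\rho$,
\eqref{eq:threepoints} and \eqref{eq:curveapprox} show that the matrix with
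columns $\Gamma_j'(\zeta(z_j))$ has an inverse of norm $O_K(1)$. Hence
\begin{equation}\label{eq:summap}
 (t_1,t_2,t_3)\longmapsto\Gamma_1(t_1)+\Gamma_2(t_2)+\Gamma_3(t_3)
\end{equation}
is bi-Lipschitz, with constants depending only on $K$, on a cube of side
$\gtrsim_K1$ about $(\zeta(z_j))_j$. We take $r(K)$ so small and $\rho_0(K)$ so
large that all values of $(t_1,t_2,t_3)$ used below lie in this cube.

\smallskip\noindent\emph{2. A local square function estimate.}
Fix $x_0\in X$. Let $x\in X$ satisfy $y:=y(x)-y(x_0)\in B_\rho$. Flatness gives
\[
 \norm{\Theta_x-\Theta_{x_0}-y\cdot\mathbf g}\lesssim\theta\rho\le1 .
\]
By \eqref{eq:curveapprox}, the function
$\Theta_x-\Theta_{x_0}-y\cdot\Gamma_j(\zeta)$ is therefore $O_K(1)$ in $C^3$ on
the disc of radius $2r$ about $z_j$. It follows from \eqref{eq:separate} that
\begin{equation}\label{eq:freeze}
 \abs{Ef_j(x)}\lesssim_K\sum_k\jp k^{-3}\abs{G_{j,k}(y)},\qquad
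 G_{j,k}(y)=E\bigl(e^{iy\cdot\Gamma_j(\zeta)}e_kf_j\bigr)(x_0).
\end{equation}
The functions $G_{j,k}$ are defined for all $y\in\R^3$. Write
$G_{j,k}=\sum_IG_{j,k,I}$ by inserting the factors $\mathbf 1_{\{\zeta\in I\}}$,
and let $t_I$ be the center of $I$. Fix a Schwartz function $\beta_3$ on $\R^3$
with compactly supported Fourier transform and $\abs{\beta_3}\ge1$ on $B_1$. The
Fourier transform of
\[
 \beta_3(y/\rho)\prod_{j=1}^3G_{j,k_j,I_j}(y)
\]
is supported within $O_K(1/\rho)$ of $\sum_j\Gamma_j(t_{I_j})$. Since
\eqref{eq:summap} is bi-Lipschitz, these supports have overlap $O_K(1)$ as
$(I_1,I_2,I_3)$ varies.

Next expand $e^{iy\cdot(\Gamma_j(t)-\Gamma_j(t_I))}$, multiplied by a cutoff, in
a Fourier series in the variable $\rho(t-t_I)$. This gives
\[
 \abs{G_{j,k,I}(y)}\lesssim_K\jp{y/\rho}^2\sum_l\jp l^{-2}
 \bigl|E\bigl(e^{il\rho\zeta}e_kf_j\mathbf 1_{\{\zeta\in I\}}\bigr)(x_0)\bigr|.
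\]
Apply Plancherel's theorem and this bound for fixed $k_1,k_2,k_3$, and then sum
\eqref{eq:freeze} by Minkowski's inequality. Writing $x(\cdot)$ for the inverse
of $y:X\to y(X)$, we obtain
\[
 \rho^{-3}\int_{y(X)\cap(y(x_0)+B_\rho)}\prod_{j=1}^3\abs{Ef_j(x(y'))}^2\dd y'
 \lesssim_K\prod_{j=1}^3\mathcal S_\rho f_j(x_0)^2 .
\]
We apply the lemma only for $q\le6$, and we assume this from now on. By
H\"older's inequality,
\begin{equation}\label{eq:localsquare}
 \rho^{-3}\int_{y(X)\cap(y(x_0)+B_\rho)}F(x(y'))^q\dd y'
 \lesssim_K\sum_{j=1}^3\mathcal S_\rho f_j(x_0)^q .
\end{equation}

\smallskip\noindent\emph{3. Integration.}
Integrate \eqref{eq:localsquare} with respect to $y(x_0)\in y(X)$. If
$y'\in y(X^\rho)$, then every point of $y'+B_\rho$ occurs as $y(x_0)$. Fubini's
theorem gives
\[
 \int_{y(X^\rho)}F(x(y'))^q\dd y'
 \lesssim_K\sum_j\int_{y(X)}\mathcal S_\rho f_j(x(y'))^q\dd y'.
\]
On $X$, the measure $\omega\dd x$ is comparable to a constant multiple of
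$\mathrm dy'$. Summing over the localizations proves the lemma.
\end{proof}

As its proof indicates, Lemma~\ref{lem:curve} is asserted for $4\le q\le6$ only.

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition~\ref{prop:broad}]
The set $\Theta(B_3)$ is semialgebraic, of bounded complexity, and of dimension
at most three. If $q\ge6$, then Lemma~\ref{lem:flat}, \eqref{eq:full}, and
Lemma~\ref{lem:direct} with $k=3$ give $\norm F_\omega\lesssim_KM$.

Suppose that $4\le q<6$. The same argument with $k=2$ shows that
\begin{equation}\label{eq:twodim}
 \int_{\{x\in B_3:\,\dist(\Theta_x,Y)\le2\rho\}}F^q\dd x\le CM^q
\end{equation}
for every semialgebraic set $Y\subset\PP$ of dimension at most two. Here $C$
depends on $K$, $\rho$, and the complexity of $Y$.

Choose a large $\rho\ge\max(\rho_0(K),4)$, to be specified below in terms of $K$
and $\delta$. Let $\theta$ be given by Lemma~\ref{lem:curve}, put
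$\eta=\min(\theta,\eta_0(K,\theta))$, and assume that $\eps_0\le\theta$.

The image of $\{J=0\}$ has dimension at most two, so this set is covered by
\eqref{eq:twodim}. On $\{J>0\}$ the fibers of $x\mapsto\Theta_x$ are finite and
have bounded cardinality, and $J\lesssim R^3$ by \eqref{eq:zeta}. Order the fibers
lexicographically, decompose dyadically in $J$ and $\omega$, and apply
Lemma~\ref{lem:flat}. This partitions $B_3\cap\{J>0\}$ into
$O_\eta((\log R)^2)$ semialgebraic sets $X$ of complexity $O_\eta(1)$ such that:
\begin{itemize}
\item $x\mapsto\Theta_x$ is injective on $X$, and $\Theta(X)$ is $\eta$-flat
along a three-dimensional space $V$;
\item $\omega$ varies by a factor of at most two on $X$;
\item either $J\le1$ on $X$, or $J$ varies by a factor of at most two on $X$.
\end{itemize}

Fix such an $X$. The orthogonal projection onto $V$ maps
$\overline{\Theta(X)}$ onto $\overline{y(X)}$, and its inverse is $2$-Lipschitz.
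The boundary of the semialgebraic set $y(X)$ has dimension at most two. So does
its preimage $Y$ in $\overline{\Theta(X)}$. If $x\in X\setminus X^\rho$, then
$y(x)$ is within $\rho$ of this boundary, and so $\dist(\Theta_x,Y)\le2\rho$.
Thus \eqref{eq:twodim} controls the integral over $X\setminus X^\rho$.

It remains to consider $X^\rho$. If $J\le1$ on $X$, then
$\abs{y(X)}\le\abs{B_3}$, and $X^\rho$ is empty. If
$\sup\DD_2^V\ge\theta$, we use Lemma~\ref{lem:direct} with $k=2$. In all other
cases we use Lemma~\ref{lem:curve}. The sets $X$ are disjoint, so
\[
 \norm F_\omega^q\le C_K\sum_{f'}\norm{\mathcal S_\rho f'}_\omega^q
 +C_{K,\rho}(\log R)^2M^q .
\]
The number of pieces $f'$ depends only on $K$. By \eqref{eq:Srho}, we can choose
$\rho$ so that the first term is at most $(\delta A)^q$.
\end{proof}

\section{The narrow estimate}\label{sec:narrow}

We now prove \eqref{eq:step}. Normalize $\norm f_2=1$. The parameters are chosen
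in the order
\[
 D,\quad\sigma,\quad K,\quad\delta,\quad\eps_0,
\]
and $R$ is large in terms of all of them. Implicit constants without subscripts
do not depend on these parameters.

\subsection{Partitioning the frequency square}

Let $D$ be a large integer. The polynomial partitioning theorem
\cite[Theorem~1.4]{Guth} provides a nonzero polynomial of degree at most $D$ such
that each component of the complement of its zero set carries $O(D^{-2})$ of the
mass of $\abs f^2$. Multiply it by the factors $u-k/D$ and $v-k/D$ for
$\abs k\le D$, and normalize. We obtain a polynomial $P$ of degree at most $7D$
with $\sup_Q\abs P=1$. Each component $U$ of $Q\setminus\{P=0\}$ satisfies
$\int_U\abs f^2\lesssim D^{-2}$. It also lies in a square of side $1/D$, which is
covered by a single cell $\psi'$ with $\abs{\psi'}\le D^{-2}$.

By Lemma~\ref{lem:thin}, we can choose $\sigma=\sigma(D)$ so that
\begin{equation}\label{eq:thinused}
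 \norm{Ef'}_\omega\le D^{-\eps}A\norm{f'}_2
\end{equation}
whenever $f'$ is supported in $\{\abs P\le\sigma\}$ or in a strip
$\{\abs{\zeta-t}\le2\sigma\}$. It therefore suffices to estimate
$g=f\mathbf 1_{\{\abs P>\sigma\}}$.

For each square $\tau$ of side $1/K$, put $g_\tau=g\mathbf 1_\tau$. We discard
the squares with $g_\tau=0$. Since $\abs{\nabla P}\lesssim_D1$ on $Q$, the
following holds for large $K$, with some $c(D)>0$:
\begin{equation}\label{eq:deep}
 \text{the points of $Q$ within distance $c(D)$ of $\tau$ lie in a single
 component $U(\tau)$.}
\end{equation}
Partition $\R$ into intervals $I$ of length $\sigma$. Let $I(\tau)$ be the
interval that contains the value of $\zeta$ at the center of $\tau$. Let $g_U$,
$g_I$, and $g_{U,I}$ be the sums of the $g_\tau$ with $U(\tau)=U$, with
$I(\tau)=I$, and with both conditions, respectively. For large $K$,
\eqref{eq:thinused} applies to each $g_I$.

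\subsection{Replacing translations by modulations}

Fix a Schwartz function $\beta$ on $\R$ with compactly supported Fourier
transform and $\abs\beta\ge1$ on $[-1,1]$. Define
\[
 \widetilde Ef'(x,s)=K^{-1/q}\beta(s/K)\,E\bigl(e^{is\zeta}f'\bigr)(x),
 \qquad [f'](x)=\norm{\widetilde Ef'(x,\cdot)}_{L^q(\R)}.
\]
Modulations preserve supports and $L^2$ norms. Hence \eqref{eq:subcell} and
\eqref{eq:thinused} remain true, up to a constant factor, with $[f']$ in place of
$Ef'$. We claim that
\begin{equation}\label{eq:modulate}
 \norm{Eg}_\omega\lesssim\norm{[g]}_\omega+K\eps_0A+M .
\end{equation}

The region $\abs x\ge2$ contributes $O(R^{-3/q})=O(M)$, by \eqref{eq:Mlower}. Let
$\abs x\le2$ and $\abs s\le K$. Let $x'$ be obtained from $x$ by subtracting
$s/\Lambda$ from its $j_0$th coordinate. Since $\Lambda\ge(\log R)^2$ and $R$ is
large, we have $x'\in B_3$ and $\omega(x)\le2\omega(x')$. By \eqref{eq:zeta},
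\[
 \norm{\Theta_x-\Theta_{x'}-s\zeta}\lesssim K\eps_0 .
\]
Assume that $K\eps_0\le1$. Applying \eqref{eq:separate} to
$b=e^{i(\Theta_x-\Theta_{x'}-s\zeta)}-1$ gives
\[
 \abs{Eg(x)}\le\bigl|E(e^{is\zeta}g)(x')\bigr|
 +CK\eps_0\sum_k\jp k^{-3}\bigl|E(e_ke^{is\zeta}g)(x')\bigr|.
\]
Take the weighted $L^q$ norm over $\abs x\le2$, and then the $L^q$ average over
$\abs s\le K$. This proves \eqref{eq:modulate}.

\subsection{The broad--narrow decomposition}

Define
\[
 \Br(x)=\max_{\GG\text{ generic}}\ \min_{\tau\in\GG}
 \norm{\widetilde Eg_\tau(x,\cdot)}_{L^2(\R)},
\]
with the value zero if there is no generic family. The function
$\widetilde Eg_\tau(x,\cdot)$ is the value at $x$ of $E$ applied to an
$L^2(\R)$-valued function that is supported in $\tau$ and has norm $O_K(1)$.
There are $O_K(1)$ families $\GG$. Proposition~\ref{prop:broad} therefore gives
\begin{equation}\label{eq:Br}
 \norm{\Br}_\omega\le C_K\delta A+C_{K,\delta}(\log R)M .
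\end{equation}

\begin{lemma}\label{lem:narrow}
If $K$ is large in terms of $D$, then for every $x\in B_3$,
\[
 [g]\lesssim\max_I\,[g_I]
 +D^{1-\frac2q+\eps}\Bigl(\sum_U[g_U]^q+\sum_{U,I}[g_{U,I}]^q\Bigr)^{1/q}
 +C_K\Br,
\]
where all the functions are evaluated at $x$.
\end{lemma}

\begin{proof}
Call $\tau$ \emph{significant} if
$\norm{\widetilde Eg_\tau(x,\cdot)}_2>\Br(x)$. The Fourier transform of
$\widetilde Eg_\tau(x,\cdot)$ is supported in the $O(1/K)$-neighborhood of
$\zeta(\tau)$. By Bernstein's inequality, every square that is not significant
satisfies $[g_\tau]\lesssim\Br$. The significant squares do not form a generic
family. Hence they all meet the zero set $H$ of a nonzero polynomial of degree at
most $D_0$.

Decompose $H\cap Q$ into $O(1)$ points and $O(1)$ open analytic arcs of length
$O(1)$, with the endpoints of the arcs among the points. We do this in such a way
that, on each arc, the derivative of $\zeta$ with respect to arc length is in
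absolute value either everywhere at most $\sigma$ or everywhere at least
$\sigma$. Arcs of the second kind are called \emph{fast}. The number of pieces
depends only on the degrees involved, and not on $\sigma$.

Call an interval $I$ \emph{bad} if it lies within $C_1\sigma$ of the value of
$\zeta$ at one of the points of the decomposition. There are $O(C_1)$ bad
intervals. On an arc that is not fast, $\zeta$ stays within $O(\sigma)$ of its
value at an endpoint. We can thus fix $C_1=O(1)$ so that the following holds for
large $K$. If $\tau$ is significant, $I(\tau)$ is not bad, and $z\in\tau\cap H$,
then $z$ lies on a fast arc, and $\zeta(z)$ is at distance at least $\sigma$ from
the values of $\zeta$ at the endpoints of that arc.

Let $g_U^\sharp$ be the sum of the $g_\tau$ over the significant $\tau$ for which
$U(\tau)=U$ and $I(\tau)$ is not bad. Then
\begin{equation}\label{eq:sharp}
 [g]\le\sum_{I\text{ bad}}[g_I]+\Bigl[\sum_Ug_U^\sharp\Bigr]+C_K\Br,
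 \qquad
 [g_U^\sharp]\le[g_U]+\sum_{I\text{ bad}}[g_{U,I}]+C_K\Br .
\end{equation}

Let $H'$ be the union of the fast arcs, and put $Z_U=\zeta(H'\cap U)\subset\R$.
Since $\zeta$ is injective on each fast arc, the sets $Z_U$ have overlap $O(1)$.
By B\'ezout's theorem, an arc either lies in $\{P=0\}$ or meets it in $O(D)$
points. Thus $Z_U$ is a union of $n_U$ disjoint intervals, where
$\sum_Un_U\lesssim D$.

We claim that the Fourier transform of $\widetilde Eg_U^\sharp(x,\cdot)$ is
supported in $Z_U$. Let $\tau$ contribute to $g_U^\sharp$, and take
$z\in\tau\cap H$. Every value within $O(1/K)$ of $\zeta(z)$ is attained by
$\zeta$ on the fast arc through $z$, at a point within $O(1/(\sigma K))$ of $z$.
For large $K$ this point lies in $U$, by \eqref{eq:deep}. This proves the claim.

Let $\Pi_U$ be the Fourier projection onto $Z_U$. Plancherel's theorem and the
boundedness of the Hilbert transform give, for $q<r<\infty$,
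\[
 \Bigl\|\sum_U\Pi_UG_U\Bigr\|_2\lesssim\Bigl(\sum_U\norm{G_U}_2^2\Bigr)^{1/2},
 \qquad
 \Bigl\|\sum_U\Pi_UG_U\Bigr\|_r\lesssim_rD\Bigl(\sum_U\norm{G_U}_r^r\Bigr)^{1/r}.
\]
Interpolation yields the corresponding bound in $L^q$ with constant
$C_rD^\vartheta$, where $\frac1q=\frac{1-\vartheta}2+\frac\vartheta r$. Fix
$r=r(q,\eps)$ so large that $\vartheta\le1-\frac2q+\eps$. Taking
$G_U=\widetilde Eg_U^\sharp(x,\cdot)$, we obtain
\[
 \Bigl[\sum_Ug_U^\sharp\Bigr]\lesssim
 D^{1-\frac2q+\eps}\Bigl(\sum_U[g_U^\sharp]^q\Bigr)^{1/q}.
\]
Together with \eqref{eq:sharp}, this proves the lemma.
\end{proof}

\subsection{Summing the pieces}

We take the norm $\norm\cdot_\omega$ in Lemma~\ref{lem:narrow}. By
\eqref{eq:thinused},
\[
 \bigl\|\max_I\,[g_I]\bigr\|_\omega
 \le\Bigl(\sum_I\norm{[g_I]}_\omega^2\Bigr)^{1/2}\lesssim D^{-\eps}A .
\]
By \eqref{eq:subcell} and the bound $\norm{g_U}_2\lesssim D^{-1}$,
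\[
 \sum_U\norm{[g_U]}_\omega^q+\sum_{U,I}\norm{[g_{U,I}]}_\omega^q
 \lesssim(D^{-2\eps}A)^q\sum_U\norm{g_U}_2^q
 \lesssim(D^{-2\eps}A)^qD^{2-q}.
\]
After taking $q$th roots, the factor $D^{2-q}$ cancels the factor $D^{1-2/q}$ in
the lemma. Combining these bounds with \eqref{eq:modulate}, \eqref{eq:Br}, and
\eqref{eq:thinused} for $f-g$, we get
\[
 \norm{Ef}_\omega\lesssim
 \bigl(D^{-\eps}+C_K\delta+K\eps_0\bigr)A+C_{K,\delta}(\log R)M .
\]
Choose $D$ large, which determines $\sigma$ and $K$. Then choose $\delta$ small,
and finally $\eps_0$ small, so that the total coefficient of $A$ is at most
$\frac12$. This proves \eqref{eq:step} and hence Proposition~\ref{prop:poly}.

\section{Proofs of the main theorems}\label{sec:main}

\subsection{Polynomial approximation}\label{sec:approx}

We prove Theorem~\ref{thm:knapp}. For the lower bound, let
$X\times\Omega\subset\mathcal W$ be a Knapp set and fix $x'\in X$. The function
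$f=e^{-i\lambda\Phi(x',\cdot)}\mathbf 1_\Omega$ satisfies
$\abs{T^\lambda f}\ge(\cos1)\abs\Omega\ge\frac12\abs\Omega$ on $X$.

For the upper bound we pass to Taylor polynomials on small boxes, as is done in
\cite{Li}. We may assume that $0<\eps<1/q$ and that $\lambda$ is large. Note that
$\KK_q(\lambda,\mathcal U)\gtrsim\lambda^{-3/q}$. Put
\[
 r=\lambda^{-\eps},\qquad R=\lambda r^2,\qquad N=\lceil11/\eps\rceil .
\]
Let $(x_0,\xi_0)\in\supp a$. By \eqref{eq:rank}, there is a matrix $\mathsf L$,
bounded together with its inverse, such that the left side of \eqref{eq:normal}
vanishes at the origin for the phase
\[
 \Psi_0(x,\xi)=r^{-2}\Phi(x_0+r\mathsf Lx,\ \xi_0+r\xi).
\]
Let $\Psi$ be the Taylor polynomial of $\Psi_0$ of degree $N$ at the origin. Then
\begin{equation}\label{eq:taylor}
 R\norm{\Psi-\Psi_0}_{C^2(B_3\times Q^*)}\lesssim\lambda r^{N+1}\le\lambda^{-10},
\end{equation}
and the left side of \eqref{eq:normal} for $\Psi$ is $O(r)$.

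Cover $\supp a$ by $O(r^{-5})$ sets of the form
$(x_0+r\mathsf LB_1)\times(\xi_0+rQ)$. On each of them, remove the amplitude by
Fourier inversion in $\xi$, rescale, and apply Proposition~\ref{prop:poly}. This
gives
\begin{equation}\label{eq:reduced}
 \norm{T^\lambda}_{L^2\to L^q}\lesssim
 r^{-5}\bigl(r^{1+3/q}R^{4\eps}\max\KK^*+\lambda^{-10}\bigr),
\end{equation}
where the maximum is over the sets of the cover.

The unit ball in \eqref{eq:Kstar} can be covered by $O(1)$ balls of any fixed
small radius. Let $X\subset B_3$ be the preimage of such a ball under
$x\mapsto\Theta_x^\psi$. By \eqref{eq:taylor}, the set
$(x_0+r\mathsf LX)\times(\xi_0+r\psi(Q))$ is a Knapp set in $\mathcal U$. Hence
$r^{1+3/q}\KK^*\lesssim\KK_q(\lambda,\mathcal U)$. Now \eqref{eq:reduced} gives
\eqref{eq:knappupper} with $9\eps$ in place of $\eps$. \qed

\subsection{The box condition on the frozen surfaces}

Let $X\subset\R^3$ and $\Omega\subset\R^2$ be open balls with
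$X\times\Omega\subset\mathcal U$. Consider Oberlin's condition \cite{Oberlin},
imposed uniformly on the frozen surfaces:
\begin{equation}\label{eq:box}
 \bigl|\{\xi\in\Omega:\gamma_x(\xi)\in B\}\bigr|\le C\abs B^{2/q}
 \quad\text{for all $x\in X$ and all rectangular boxes $B\subset\R^3$.}
\end{equation}
The boxes may have any orientation. The same bound then holds for all
parallelepipeds, with a larger constant.

\begin{lemma}\label{lem:frozen}
If $4\le q<\infty$, \eqref{eq:box} holds, and $\supp a\subset X\times\Omega$, then
\[
 \norm{T^\lambda}_{L^2\to L^q}\le C_\eps\lambda^{-3/q+\eps}\qquad(\eps>0).
\]
The constant is uniform over phases and amplitudes in bounded subsets of
$C^\infty$, provided that \eqref{eq:rank} and \eqref{eq:box} hold uniformly and
the amplitudes are supported in a fixed compact set.
\end{lemma}

\begin{proof}
In the notation of Section~\ref{sec:approx}, it suffices by \eqref{eq:reduced} to
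prove that $\KK^*\lesssim r^{-1}R^{-3/q}$. Cells with $\abs\psi\le R^{-6/q}$
satisfy this bound trivially, so we assume that $\abs\psi>R^{-6/q}$.

Let $Rs_1,Rs_2,Rs_3$ be the singular values of the differential of
$x\mapsto\Theta_x^\psi$ at a point $x\in B_3$. Then $s_j\lesssim1$, and the
Jacobian is $J(x)=R^3s_1s_2s_3$. The set $\nabla_x\Psi(x,\psi(Q))$ lies in a box
with sides $O(s_j)$. By \eqref{eq:taylor}, the map $\gamma_{x_0+r\mathsf Lx}$
sends $\xi_0+r\psi(Q)$ into a parallelepiped of volume
$O(s_1s_2s_3+\lambda^{-10})$. Hence \eqref{eq:box} gives
\[
 r^q\abs\psi^{q/2}\lesssim s_1s_2s_3+\lambda^{-10}.
\]
The left side is at least $\lambda^{-4}$, so the last term can be absorbed. We
obtain $J\gtrsim r^qR^3\abs\psi^{q/2}$ on $B_3$.

Let $X'=\{x\in B_3:\norm{\Theta_x^\psi-P}\le1\}$. The Jacobian $J$ is at most the
sum of the absolute Jacobians of the projections of $\Theta^\psi_x$ onto triples
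of coordinates of $\PP$. Each such projection maps $X'$ into a unit ball. By
B\'ezout's theorem, each point has $O(1)$ nondegenerate preimages. The area
formula gives $\int_{X'}J\lesssim1$, and therefore
$\abs\psi^{1/2}\abs{X'}^{1/q}\lesssim r^{-1}R^{-3/q}$. All the constants have the
stated uniformity.
\end{proof}

\subsection{Stability of the box condition}

We use the following consequence of the theorems of Varchenko \cite{Varchenko}
and Karpushkin \cite{Karpushkin}; see also Phong, Stein, and Sturm \cite{PSS}.
It is special to two variables.

\begin{theorem}[Varchenko, Karpushkin]\label{thm:karp}
Let $F\ne0$ be a real polynomial on $\R^2$ of degree at most $N$, with $F(0)=0$
and $\nabla F(0)=0$. Let $0<s<1/h(F)$. There are $r_0,C>0$ such that
\[
 \bigl|\{z:\abs z\le r_0,\ \abs{\widetilde F(z)}\le t\}\bigr|\le Ct^s\qquad(t>0)
\]
for all real polynomials $\widetilde F$ of degree at most $N$ that are
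sufficiently close to $F$.
\end{theorem}

\begin{lemma}\label{lem:stable}
If $\qc(\gamma_{x_0},\xi_0)<q<\infty$, then \eqref{eq:box} holds on some
neighborhood $X\times\Omega$ of $(x_0,\xi_0)$.
\end{lemma}

\begin{proof}
Write $\qc=\qc(\gamma_{x_0},\xi_0)$. Choose $N$ with $2/\qc-5/N\ge2/q$, and put
$s=2/\qc-3/N$. For an orthonormal basis $\nu=(\nu_1,\nu_2,\nu_3)$, set
\[
 F_{x,\xi,\nu}(z)=\prod_{j=1}^3\nu_j\cdot\bigl(\gamma_x(\xi+z)-\gamma_x(\xi)\bigr).
\]
A superscript $N$ will denote the Taylor polynomial of degree $N$ at $z=0$.

Suppose that coordinates $y$ and weights $\kappa$ are admissible for $F^N$ in
\eqref{eq:height}. Since $F-F^N$ vanishes to order $N+1$, the weights
$\kappa_j+1/N$ are admissible for $F$. Hence
\[
 \frac1{h(F^N_{x_0,\xi_0,\nu})}\ge\frac1{h(F_{x_0,\xi_0,\nu})}-\frac2N
 \ge\frac2{\qc}-\frac2N>s .
\]
The set of orthonormal bases is compact. By Theorem~\ref{thm:karp}, there are a
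neighborhood $X\times\Omega$ and $r_0>0$ such that
\begin{equation}\label{eq:uniformsub}
 \bigl|\{\abs z\le r_0:\abs{F^N_{x,\xi,\nu}(z)}\le t\}\bigr|\lesssim t^s
\end{equation}
uniformly in $(x,\xi)\in X\times\Omega$ and in $\nu$.

Let $B$ be a box with axes $\nu$ and volume $t$, which we may assume to be small.
Put $\Omega_B=\{\xi\in\Omega:\gamma_x(\xi)\in B\}$, and cover $\Omega$ by
$O(t^{-2/N})$ squares of side $t^{1/N}$. If $\xi$ and $\xi+z$ belong to
$\Omega_B$ and to the same square, then $\abs{F_{x,\xi,\nu}(z)}\le t$. By Taylor's
theorem, $\abs{F^N_{x,\xi,\nu}(z)}\lesssim t$. Applying \eqref{eq:uniformsub} once
in each square that meets $\Omega_B$ gives
$\abs{\Omega_B}\lesssim t^{s-2/N}\le t^{2/q}$.
\end{proof}

\subsection{Removing the loss}

We prove Theorem~\ref{thm:main}(i) by the dyadic argument of Tomas \cite{Tomas}.
By a partition of unity, it suffices to treat amplitudes supported in a small
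neighborhood of a point $(x_0,\xi_0)$ with $\qc(\gamma_{x_0},\xi_0)<q$. Choose
$q_0$ strictly between these two numbers. By Lemma~\ref{lem:stable}, we may assume
that \eqref{eq:box} holds with exponent $q_0$ on $X\times\Omega\supset\supp a$.

Let $1\le R\le\lambda$, and let $x_1$ lie in the projection of $\supp a$ to
$\R^3$. For $x$ in a small fixed ball about the origin, the phases
\[
 \frac\lambda R\Bigl[\Phi\Bigl(x_1+\frac R\lambda x,\xi\Bigr)-\Phi(x_1,\xi)\Bigr]
\]
are bounded in $C^\infty$, and their frozen surfaces are among those of $\Phi$.
Apply Lemma~\ref{lem:frozen} to them with $R$ in place of $\lambda$. After scaling
back and using a bounded covering, we have
\begin{equation}\label{eq:local}
 \norm{T^\lambda f}_{L^{q_0}(B)}\lesssim_\eps R^\eps\lambda^{-3/q_0}\norm f_2
\end{equation}
for every ball $B$ of radius $O(R/\lambda)$.

Let $k(x,x')$ be the kernel of $T^\lambda(T^\lambda)^*$. Since $\qc$ is finite,
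none of the functions $\nu\cdot(\gamma_{x_0}-\gamma_{x_0}(\xi_0))$ with
$\abs\nu=1$ is flat at $\xi_0$. By compactness, each of them has a derivative of
bounded positive order at $\xi_0$ that is bounded below in absolute value. The
function $(\Phi(x,\cdot)-\Phi(x',\cdot))/\abs{x-x'}$ is close in $C^\infty$ to
$\nu\cdot\gamma_{x_0}$, where $\nu=(x-x')/\abs{x-x'}$. If the neighborhood is
small enough, van der Corput's lemma in the form
\cite[Chapter~VIII, Proposition~5]{Stein} gives
\begin{equation}\label{eq:decay}
 \abs{k(x,x')}\lesssim(1+\lambda\abs{x-x'})^{-\sigma}
\end{equation}
for some $\sigma>0$.

Write $k=\sum_{j\ge0}k_j$ by a smooth dyadic partition of unity in
$\lambda(x-x')$. The kernel $k_j$ couples only points at distance
$O(2^j/\lambda)$. Decompose $\R^3$ into cubes of this size, separate the variables
in the cutoff by Fourier inversion, and use \eqref{eq:local}. This bounds the
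operator with kernel $k_j$ from $L^{q_0'}$ to $L^{q_0}$ by
$C_\eps2^{2j\eps}\lambda^{-6/q_0}$. By \eqref{eq:decay}, its norm from $L^1$ to
$L^\infty$ is $O(2^{-j\sigma})$. Interpolation bounds its norm from $L^{q'}$ to
$L^q$ by
\[
 C_\eps\lambda^{-6/q}\,2^{j(2\eps q_0/q-\sigma(1-q_0/q))}.
\]
For small $\eps$ this is summable in $j$, and \eqref{eq:ST} follows. The constant
is uniform over amplitudes that have a common compact support and lie in a
bounded subset of $C^\infty$. \qed

\subsection{Necessary conditions}\label{sec:necessary}

Suppose that \eqref{eq:ST} holds and that $a(x_0,\xi_0)\ne0$. Apply
\eqref{eq:ST} to $e^{-i\lambda\Phi(x_0,\cdot)}f$, put $x=x_0+x'/\lambda$, and let
$\lambda\to\infty$. With $\gamma=\gamma_{x_0}$, Fatou's lemma gives
\begin{equation}\label{eq:extension}
 \Bigl\|\int e^{ix'\cdot\gamma(\xi)}f(\xi)\dd\xi\Bigr\|_{L^q(\R^3)}\lesssim\norm f_2
\end{equation}
for all $f$ supported near $\xi_0$. We show that \eqref{eq:extension} forces
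$q\ge\qc(\gamma,\xi_0)$.

Fix a basis $\nu_1,\nu_2,\nu_3$, and put
$\ell_j=\nu_j\cdot(\gamma-\gamma(\xi_0))$. Let $y$ and $\kappa$ be admissible in
\eqref{eq:height} for $\ell_1\ell_2\ell_3$. The weighted order of a product of
Taylor series is the sum of the weighted orders of the factors. Hence there are
$m_j\ge0$ with $m_1+m_2+m_3=1$ such that $\abs{\ell_j}\lesssim t^{m_j}$ on the set
\[
 \Omega_t=\{\abs{y_1}\le t^{\kappa_1},\ \abs{y_2}\le t^{\kappa_2}\}
\]
for all small $t>0$. Take $f=\mathbf 1_{\Omega_t}$. The integral in
\eqref{eq:extension} has modulus $\gtrsim\abs{\Omega_t}$ when
$x'=\sum_js_j\nu_j$ with $\abs{s_j}\le ct^{-m_j}$. Therefore
\[
 t^{(\kappa_1+\kappa_2)/2-1/q}\lesssim1\qquad(t\to0),
\]
which means that $q\ge2/(\kappa_1+\kappa_2)$. This proves
Theorem~\ref{thm:main}(ii).

Finally, let $\qc(\gamma_{x_0},\xi_0)<q<\infty$. The previous subsection proves
\eqref{eq:ST} for every amplitude supported sufficiently near $(x_0,\xi_0)$. By
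part~(ii), $\qc(\gamma_x,\xi)\le q$ near that point. This proves part~(iii). \qed

\section{Proofs of the consequences}\label{sec:consequences}

\subsection{Proof of Corollary~\ref{cor:restriction}}

Apply Theorem~\ref{thm:main} to $\Phi(x,\xi)=x\cdot\gamma(\xi)$. If
$q>\qc(\gamma,0)$, then parts (iii) and (i) give \eqref{eq:ST} for an amplitude
that equals one near the origin. Replacing $x$ by $x/\lambda$ and letting
$\lambda\to\infty$ yields the extension estimate. The converse was proved in
Section~\ref{sec:necessary}. A flat perturbation of $\phi$ changes each product in
\eqref{eq:qc} by a flat function, so it does not change $\qc$. \qed

\subsection{Proof of Corollary~\ref{cor:eigen}}

The sufficiency follows from the standard reduction of quasimode estimates to
oscillatory integral operators; see \cite{KTZ} and \cite[Chapter~10]{Zworski}.
This reduction uses no curvature, and we recall its steps.

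Put $\hbar=1/\lambda$, and let $u=\chi_\lambda u$ have $L^2$ norm one. Then $u$ is
semiclassically localized near $\{p=1\}$, and $(\hbar\mathsf P-1)u=O_{L^2}(\hbar)$.
By a microlocal partition of unity, we may assume that $u$ is localized near one
point of $\{p=1\}$. By homogeneity $\nabla_\xi p\ne0$ there, say
$\partial_{\xi_3}p\ne0$. Then $p-1$ is a nonvanishing multiple of
$\xi_3-b(x,\xi')$, where $b$ is real and $\xi'=(\xi_1,\xi_2)$. Consequently
\[
 \bigl(\hbar D_{x_3}-b(x,\hbar D_{x'})\bigr)u=O_{L^2}(\hbar).
\]
By Duhamel's formula and Minkowski's inequality, it suffices to bound the
propagator of this equation from $L^2(\R^2)$ to $L^q(\R^3)$, for short times and
on microlocalized data.

Up to an error $O(\hbar^\infty)$, this propagator equals
$(2\pi\hbar)^{-1}T^{1/\hbar}\mathcal F_\hbar$. Here $\mathcal F_\hbar$ is the
unitary semiclassical Fourier transform on $\R^2$, and the amplitude is bounded
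in $C^\infty$. The phase solves
$\partial_{x_3}\Phi=b(x,\nabla_{x'}\Phi)$ with initial value $x'\cdot\xi'$. It
satisfies \eqref{eq:rank}, and its frozen surfaces are open subsets of the
cospheres. For $q>\qc(\mathsf P)$, Theorem~\ref{thm:main}(i) gives
$\norm u_q\lesssim\hbar^{-1+3/q}$, which is \eqref{eq:cluster}.

Conversely, assume \eqref{eq:cluster}. Let $\varphi\in C_c^\infty(-1,1)$ be real
and nonzero, and fix $0<\tau<1/2$. Summing over $O(\tau\lambda)$ spectral
clusters, we have for large $\lambda$
\[
 \Bigl\|\varphi\Bigl(\frac{\lambda^{-1}\mathsf P-1}\tau\Bigr)\Bigr\|_{L^2\to L^q}
 \lesssim\tau^{1/2}\lambda^{3(\frac12-\frac1q)}.
\]
The operator on the left is a semiclassical pseudodifferential operator with
principal symbol $\varphi((p-1)/\tau)$. In local coordinates, apply it to
$v(\lambda(x-x_0))$ with $v\in C_c^\infty(\R^3)$. Rescaling and letting
$\lambda\to\infty$ gives
\[
 \Bigl\|\varphi\Bigl(\frac{p(x_0,D)-1}\tau\Bigr)v\Bigr\|_{L^q(\R^3)}
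 \lesssim\tau^{1/2}\norm v_2,
\]
uniformly in $\tau$. By duality,
\[
 \frac1\tau\int\varphi\Bigl(\frac{p(x_0,\xi)-1}\tau\Bigr)^2
 \abs{\widehat g(\xi)}^2\dd\xi\lesssim\norm g_{q'}^2
\]
for Schwartz functions $g$. As $\tau\to0$, this becomes the $L^{q'}\to L^2$
restriction estimate for the cosphere at $x_0$. By Section~\ref{sec:necessary},
$q\ge\qc(\mathsf P)$. \qed

\begin{remark}\label{rem:higher}
The stability statements fail in higher dimensions. The graph of $\abs\xi^8$,
$\xi\in\R^3$, is convex and of finite line type. By \cite{BNW}, smooth compactly
supported measures on it have Fourier decay of order $3/8$. By Greenleaf's theorem
\cite{Greenleaf}, the local $L^2\to L^q$ extension estimate then holds for
$q\ge22/3$. On the other hand, for small $s>0$ the function $(\abs\xi^2-s)^4$ is
at most $t$ on a set of measure $\gtrsim_st^{1/4}$ near the origin. Testing on
this set forces $q\ge8$ for its graph. Thus the critical exponent is not upper
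semicontinuous in $\R^4$.

Now add a variable $w$. The same two arguments apply to the graphs in $\R^5$ of
\[
 \abs\xi^8\qquad\text{and}\qquad\bigl(\abs\xi^2-e^{-1/w^2}\bigr)^4 .
\]
These functions differ by a function that is flat at the origin. The first has
critical exponent at most $22/3$ there, and the second at least $8$.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{BS} J.-G. Bak and A. Seeger, Extensions of the Stein--Tomas theorem,
\emph{Math. Res. Lett.} 18 (2011).

\bibitem{BCR} J. Bochnak, M. Coste, and M.-F. Roy, \emph{Real Algebraic
Geometry}, Springer, 1998.

\bibitem{BD} J. Bourgain and C. Demeter, Mean value estimates for Weyl sums in two
dimensions, \emph{J. Lond. Math. Soc.} 94 (2016).

\bibitem{BG} J. Bourgain and L. Guth, Bounds on oscillatory integral operators
based on multilinear estimates, \emph{Geom. Funct. Anal.} 21 (2011).

\bibitem{BNW} J. Bruna, A. Nagel, and S. Wainger, Convex hypersurfaces and Fourier
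transforms, \emph{Ann. of Math.} 127 (1988).

\bibitem{FO} K. Fujita and Y. Odaka, On the K-stability of Fano varieties and
anticanonical divisors, \emph{Tohoku Math. J.} 70 (2018).

\bibitem{Greenleaf} A. Greenleaf, Principal curvature and harmonic analysis,
\emph{Indiana Univ. Math. J.} 30 (1981).

\bibitem{Guth} L. Guth, A restriction estimate using polynomial partitioning,
\emph{J. Amer. Math. Soc.} 29 (2016).

\bibitem{GK} L. Guth and N. H. Katz, On the Erd\H os distinct distances problem in
the plane, \emph{Ann. of Math.} 181 (2015).

\bibitem{Hormander} L. H\"ormander, Oscillatory integrals and multipliers on
$FL^p$, \emph{Ark. Mat.} 11 (1973).

\bibitem{IM} I. A. Ikromov and D. M\"uller, \emph{Fourier Restriction for
Hypersurfaces in Three Dimensions and Newton Polyhedra}, Ann. of Math. Stud. 194,
Princeton University Press, 2016.

\bibitem{Karpushkin} V. N. Karpushkin, A theorem concerning uniform estimates of
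oscillatory integrals when the phase is a function of two variables,
\emph{J. Soviet Math.} 35 (1986).

\bibitem{KTZ} H. Koch, D. Tataru, and M. Zworski, Semiclassical $L^p$ estimates,
\emph{Ann. Henri Poincar\'e} 8 (2007).

\bibitem{Kurdyka} K. Kurdyka, On a subanalytic stratification satisfying a Whitney
property with exponent 1, in \emph{Real Algebraic Geometry (Rennes, 1991)},
Lecture Notes in Math. 1524, Springer, 1992.

\bibitem{KP} K. Kurdyka and A. Parusi\'nski, Quasi-convex decomposition in
o-minimal structures. Application to the gradient conjecture,
\emph{Adv. Stud. Pure Math.} 43 (2006).

\bibitem{Li} J. Li, $L^2$ affine Fourier restriction theorems for smooth surfaces
in $\R^3$, arXiv:2210.15015.

\bibitem{LWW} W. Li, H. Wang, and H. Wang, Stability of Fourier restriction for a
class of finite type surfaces in $\R^3$, arXiv preprint, October 2026.

\bibitem{MSS} G. Mockenhaupt, A. Seeger, and C. D. Sogge, Local smoothing of
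Fourier integral operators and Carleson--Sj\"olin estimates,
\emph{J. Amer. Math. Soc.} 6 (1993).

\bibitem{Muller} D. M\"uller, Problems of harmonic analysis related to finite-type
hypersurfaces in $\R^3$, and Newton polyhedra, in \emph{Advances in Analysis: The
Legacy of Elias M. Stein}, Princeton University Press, 2014.

\bibitem{Oberlin} D. M. Oberlin, Affine dimension: measuring the vestiges of
curvature, \emph{Michigan Math. J.} 51 (2003).

\bibitem{Palle} L. Palle, Mixed norm Strichartz-type estimates for hypersurfaces in
three dimensions, \emph{Math. Z.} 297 (2021).

\bibitem{PSS} D. H. Phong, E. M. Stein, and J. A. Sturm, On the growth and
stability of real-analytic functions, \emph{Amer. J. Math.} 121 (1999).

\bibitem{SS} A. Seeger and C. D. Sogge, Bounds for eigenfunctions of differential
operators, \emph{Indiana Univ. Math. J.} 38 (1989).

\bibitem{Sogge} C. D. Sogge, Concerning the $L^p$ norm of spectral clusters for
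second-order elliptic operators on compact manifolds, \emph{J. Funct. Anal.} 77
(1988).

\bibitem{Stein} E. M. Stein, \emph{Harmonic Analysis: Real-Variable Methods,
Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\bibitem{Tomas} P. A. Tomas, A restriction theorem for the Fourier transform,
\emph{Bull. Amer. Math. Soc.} 81 (1975).

\bibitem{Varchenko} A. N. Varchenko, Newton polyhedra and estimation of oscillating
integrals, \emph{Funct. Anal. Appl.} 10 (1976).

\bibitem{Zworski} M. Zworski, \emph{Semiclassical Analysis}, Grad. Stud. Math. 138,
American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
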